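\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\def\proof{\noindent{\bf Proof:}\hskip10pt}
\def\QED{\hfill $\Box$\medskip}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\e{{\rm e}}
\def\d{{\rm d}}
\def\ind{{\bf 1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{L\'evy processes in a moving half-line\\ and the universal form of Bramson's correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish a Wiener--Hopf type factorization for a random walk, or a sampled L\'evy process, in a half-line whose endpoint moves along a superadditive curve. The two factors obey bounds that require no moment or regularity assumption. We deduce that for every non-degenerate L\'evy process, the rightmost particle of the associated branching process at time $t$ is found where the mean number of particles is of order $t$. The same holds for branching random walks. When the displacements are independent, we obtain convergence in distribution for every non-degenerate non-lattice law with a positive exponential moment, and for every long-tailed law.
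\end{abstract}

\section{Introduction}

Let $M_t$ be the position at time $t$ of the rightmost particle of a Brownian motion that splits in two at unit rate. Bramson \cite{Br1} proved that $M_t-\sqrt2\,t+\frac{3}{2\sqrt2}\log t$ converges in distribution. His centering has a description in which Gaussian tails do not appear: it is the level $x$ at which
\begin{equation}\label{rule}
E(\hbox{number of particles above $x$ at time $t$})\asymp t\,.
\end{equation}
The factor $t$ comes from the ballot theorem. It was extracted for branching random walks, by means of cyclic shifts, by McDiarmid \cite{McD} and in sharp form by Addario-Berry and Reed \cite{AR}.

Other motions have been treated one class at a time. The coefficient $3/2$ persists when a critically tilted walk exists and is centered with finite variance; see Hu and Shi \cite{HS}, \cite{AR}, and A\"{\i}d\'ekon \cite{Ai} for convergence in distribution. Other coefficients appear when the tilted walk is asymptotically stable (Liu and Zhang \cite{LZ}), or has a drift and a polynomial tail (Barral, Hu and Madaule \cite{BHM}). The extremes are of a different order for regularly varying displacements (Durrett \cite{Du}) and for stretched exponential ones (Gantert \cite{Ga}, Dyszewski, Gantert and H\"ofelsauer \cite{DGH}). A similar list exists for nonlocal Fisher--KPP equations, see \cite{CR,Gr}. Each of these works relies on moments or on the precise form of the tails. The tightness theorem of Bramson and Zeitouni \cite{BZ} also needs a tail condition, and does not identify the centering. To our knowledge, the position of the rightmost particle has not been determined for a general motion.

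The difficulty lies in fluctuation theory. For a fixed half-line, the Wiener--Hopf factorization and the renewal functions of the ladder heights are available for every L\'evy process. They underlie, for instance, the duality and time-reversal identities of Bertoin and Savov \cite{BS}. The half-line which matters for a branching process has a moving endpoint, and this endpoint need not stay near any straight line. When the L\'evy measure has sparse large atoms, it resembles a staircase.

Our starting observation is that superadditivity of the endpoint can replace linearity. We cut Spitzer's measure $n^{-1}P(\xi_n\in\d x)$ along the curve \eqref{rule} and exponentiate the two pieces. This gives a factorization whose terms are explicit and positive, and which we can estimate for an arbitrary law (Theorem \ref{T1}).

The main application is that {\it the rule \eqref{rule} is universal}. Let particles move as a L\'evy process $\xi$ and split in two at rate $\gamma$. Outside one explicit degenerate family, we show that for any levels $x_t$,
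$$P(M_t>x_t)\to0\iff \frac{\e^{\gamma t}P(\xi_t>x_t)}{t}\to0\,,\qquad
P(M_t>x_t)\to1\iff \frac{\e^{\gamma t}P(\xi_t>x_t)}{t}\to\infty\,.$$
This is Corollary \ref{C1}; it follows from a result for branching random walks, Theorem \ref{T2}. One positive exponential moment then suffices for tightness around the level \eqref{rule}, and the same level solves an inverse first-passage problem up to a bounded error (Corollary \ref{C2}). For independent displacements, Theorem \ref{T3} gives the limit law in a single formula, which covers light and heavy tails together. The generality concerns the motion only. We assume throughout that there is no extinction and that the offspring has a second moment, whereas \cite{Ai} allows more general reproduction laws.

Section 2 is devoted to the factorization. Section 3 contains the applications, in the order just described.

\section{Factorization in a moving half-line}

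\subsection{Notation and first estimates}

Let $\mu$ be a measure on $\R$ with finite mass $m>1$. The example to keep in mind is $\mu(\d x)=\e^{\gamma}P(\xi_1\in\d x)$. {\bf We always assume that if the support of $\mu$ has a largest point, then this point has mass less than $1$.} For a L\'evy process, this only excludes a linear drift minus a compound Poisson subordinator with jump rate in $[0,\gamma]$. The rule \eqref{rule} fails when that mass equals $1$, because of the $\log\log$ correction found in \cite{Br2}.

For a finite signed measure $\alpha$, we write $\bar\alpha(x)=\alpha((x,\infty))$ and $\alpha*f(x)=\int f(x-y)\alpha(\d y)$. Thus $\alpha*\bar\alpha'=\alpha'*\bar\alpha$. We set
$$N_n=\mu^{*n}\quad(n\geq0)\,,\qquad \ell_n=N_n/n\quad(n\geq1)\,.$$
Elements of $\R^n$ are called words. They are weighted by $\mu^{\otimes n}$, and $S_j$ denotes the sum of the first $j$ letters. We often use the obvious inequality
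\begin{equation}\label{super}
N_j([y,\infty))\,\bar N_{n-j}(x-y)\leq\bar N_n(x)\,.
\end{equation}

Let $\hat\mu(\vartheta)=\int\e^{\vartheta y}\mu(\d y)\in(0,\infty]$ and $c_*=\inf_{\vartheta>0}\vartheta^{-1}\log\hat\mu(\vartheta)$, which may be infinite. Cram\'er's theorem, which needs no moment assumption (\cite{DZ}, Section 2.2.1), states that
$$\lim_{n\to\infty}\frac1n\log N_n([an,\infty))=\Gamma(a):=\inf_{\vartheta\geq0}\left(\log\hat\mu(\vartheta)-\vartheta a\right).$$
We have $\Gamma(a)>0$ for $a<c_*$, because $\log\hat\mu(\vartheta)\geq\vartheta c_*$ and $\liminf_{\vartheta\to0}\hat\mu(\vartheta)\geq m$.

\begin{lemma}\label{L1}
There exist $a<c_*$ and an integer $T\geq1$ such that $\mu([a,\infty))<1$ and $\bar N_T(aT)>2(T+1)$.
\end{lemma}

\proof Let $a_0=\inf\{a:\bar\mu(a)<1\}$, so that $\mu([a_0,\infty))\geq1$. By our standing assumption, $p=\bar\mu(a_0+h)\in(0,1)$ for some $h>0$. Then
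$$\e^{-\vartheta a_0}\hat\mu(\vartheta)\geq1+p(\e^{\vartheta h}-1)\geq\e^{\vartheta ph}\,,$$
so $c_*>a_0$. Take $a\in(a_0,c_*)$ and $T$ large. \QED

Translating $\mu$ only adds a drift to the processes, so we may take $a=0$. From now on, for some $\eta>0$,
\begin{equation}\label{norm}
\mu([0,\infty))\leq1-\eta\,,\qquad\bar N_T(0)>2(T+1)\,.
\end{equation}
In this section, the constants $C,\varepsilon,\kappa$ depend only on $\eta$, $T$ and an upper bound for $m$. By \eqref{super} and \eqref{norm},
\begin{equation}\label{double}
\bar\ell_{n+T}(x)\geq2\bar\ell_n(x)\qquad(n\geq1,\ x\in\R)\,.
\end{equation}

\begin{lemma}\label{L2}
There are $\varepsilon\in(0,1/4)$ and $\kappa>0$ such that the words of length $n$ with fewer than $\varepsilon n$ negative letters have weight at most $\e^{-2\kappa n}$. Moreover $\bar N_n(x)\leq\e^{-2\kappa n}+C\bar N_{n-1}(x)$.
\end{lemma}

\proof The weight is at most $\rho^{-\varepsilon n}(1-\eta+\rho m)^n$ for every $\rho\in(0,1)$. Choose $\rho$ small, then $\varepsilon$ small. By symmetry, the other words with $S_n>x$ have weight at most $\varepsilon^{-1}\mu^{\otimes n}(S_1<0,S_n>x)\leq\varepsilon^{-1}m\bar N_{n-1}(x)$. \QED

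\subsection{A window estimate}

The next lemma replaces the local limit theorem. It says that a bridge rarely visits a region where $\bar\ell$ has a prescribed order of magnitude. Put
$$\omega(t)=\min(t,1/t)^{1/8}\quad(t>0)\,,\qquad\omega(0)=0\,.$$

\begin{lemma}\label{L3}
If $\bar N_n(x)\geq\e^{-\kappa n}$, then for every $z>0$ and every integer $J\geq1$,
$$\sum_{j:\ J\leq j\wedge(n-j)<2J}\ell_{n-j}*\left(\bar\ell_j\,\omega(\bar\ell_j/z)\right)(x)\leq CJ^{-1/2}\,\bar\ell_n(x)\,.$$
\end{lemma}

\proof We may assume $J\leq n/2$. Since $j(n-j)\geq Jn/2$, the left-hand side is at most
$$\frac{2}{Jn}\int\ind_{\{S_n>x\}}\,\Sigma\ \d\mu^{\otimes n}\,,\qquad\hbox{where}\quad\Sigma=\sum_j\omega\left(\bar\ell_j(x-S_n+S_j)/z\right),$$
with the same range of $j$. As $\Sigma\leq2J$, the words of Lemma \ref{L2} contribute at most $4\e^{-\kappa n}\bar\ell_n(x)$, which is acceptable. Both $\mu^{\otimes n}$ and $S_n$ are invariant under permutations of the letters. It thus suffices to fix a word with at least $\varepsilon n$ negative letters, to permute it uniformly at random, and to show that $E(\Sigma)\leq C\sqrt J$.

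Mark $p=\lceil\varepsilon n\rceil\leq n/2$ negative letters. Condition on the relative order of the marked letters and on that of the unmarked ones, and let $\sigma_i$ and $\sigma'_k$ be the corresponding partial sums. If $I_j$ is the number of marked letters among the first $j$, then $S_j=\sigma_{I_j}+\sigma'_{j-I_j}$. The variable $I_j$ is hypergeometric and independent of the conditioning, and Stirling's formula gives
$$\max_iP(I_j=i)\leq C\left(1+j\wedge(n-j)\right)^{-1/2}.$$
With $y=x-S_n$, the conditional mean of $\Sigma$ is
\begin{equation}\label{columns}
\sum_{i,k}P(I_{i+k}=i)\ \omega\left(\bar\ell_{i+k}(y+\sigma_i+\sigma'_k)/z\right),
\end{equation}
where $j=i+k$ runs over the same range as before.

Fix $k$. Since $\sigma_i$ decreases with $i$, \eqref{double} shows that the argument of $\omega$ at least doubles when $i$ increases by $T$. The sum over $i$ of the factors $\omega(\cdot)$ is therefore at most $C$. For the terms with $j\leq n/2$, we have $k\leq j<2J$, and the probability in \eqref{columns} is at most $C(1+k)^{-1/2}$. For the terms with $j>n/2$, the integer $k'=n-p-k$ satisfies $0\leq k'\leq n-j<2J$, and the probability is at most $C(1+k')^{-1/2}$. Summing over $k$ gives $C\sqrt J$. \QED

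\subsection{The two factors}

The endpoint of our half-line is defined by $b_0=0$ and
$$b_n=\sup\{x:\bar N_n(x)>n+1\}\in[-\infty,\infty)\qquad(n\geq1)\,.$$
For $n\geq1$, we have $x<b_n$ if and only if $\bar N_n(x)>n+1$. As $(j+1)(k+1)\geq j+k+1$, \eqref{super} gives
\begin{equation}\label{add}
b_{j+k}\geq b_j+b_k\,.
\end{equation}
We split $\ell_n=\lambda_n+\beta_n$ into the two positive measures determined by
$$\bar\lambda_n=\min(\bar\ell_n,1+1/n)\,.$$
Then $\lambda_n$ is carried by $[b_n,\infty)$ and has mass at most $2$, while $\beta_n$ is carried by $(-\infty,b_n]$. We set $\lambda_0=\beta_0=0$.

We identify a sequence $(\alpha_n)_{n\geq0}$ of measures with the formal series $\sum s^n\alpha_n$. The product is thus $(\alpha\star\alpha')_n=\sum_{j=0}^n\alpha_j*\alpha'_{n-j}$, and the same formula is used when $\alpha'$ is a sequence of functions. For this product, define
$$\nu=\exp(\lambda)\,,\qquad\check\nu=\exp(-\lambda)\,,\qquad D=\exp(\beta)\,.$$
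Note that $|\check\nu_n|\leq\nu_n$. If the curve $b$ were replaced by $0$, then $\nu$ and $D$ would be the space-time renewal measures of the two ladder processes, by the Spitzer--Baxter identity (\cite{Fe}, Section XVIII.3).

\begin{theorem}\label{T1}
{\rm (i)} We have $\nu\star D=N$; in particular $\nu_n\leq N_n$ and $D_n\leq N_n$. The measure $D_n$ is carried by $(-\infty,b_n]$. For $n\geq1$,
$$\bar\nu_n=\mu*\bar\nu_{n-1}\ \hbox{ on }[b_n,\infty)\,,\qquad\bar\nu_n\geq1\ \hbox{ on }(-\infty,b_n)\,.$$

\noindent{\rm (ii)} For $n\geq1$, we have on the whole line
$$\bar\nu_n\leq(\nu\star\bar\nu)_n\leq C\,\bar\ell_n^{\,7/8}\,,\qquad\bar D_n\leq C\,\bar\ell_n^{\,7/4}\,.$$

\noindent{\rm (iii)} If $\bar N_n(x)\geq\e^{-\kappa n}$ and $K\geq1$, then
$$\sum_{K<j<n-K}\nu_j*\bar\nu_{n-j}(x)\leq CK^{-1/4}\,\bar\ell_n(x)^{7/8}\,.$$

\noindent{\rm (iv)} For $0\leq j<n$, we have on the whole line
$$D_j*\bar\lambda_{n-j}^{\,7/4}\leq C\left(1+j\wedge(n-j)\right)^{-7/4}\,\bar\ell_n^{\,7/4}\,.$$
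\end{theorem}

The exponents are not optimal. What matters is that $\nu_n$ and $D_n$ are smaller than $N_n$ by the ballot factor $n$ near the curve. As in the work of Chover, Ney and Wainger \cite{CNW}, we control the exponential series through a convolution inequality.

\begin{lemma}\label{L4}
If $\bar N_n(x)\geq\e^{-\kappa n}$, then for every $K>0$,
$$\sum_{j:\ j\wedge(n-j)\geq K}\lambda_j*\bar\ell_{n-j}^{\,7/8}(x)\leq CK^{-1/4}\,\bar\ell_n(x)^{7/8}\,.$$
\end{lemma}

\proof Write $\lambda_j=\sum_{h\geq0}\lambda_{j,h}$, where $\bar\lambda_{j,h}=(\bar\lambda_j\wedge2^{1-h})-(\bar\lambda_j\wedge2^{-h})$. The measure $\lambda_{j,h}$ has mass at most $2^{-h}$, and
$$\bar\lambda_{j,h}\leq2^{-h}\ind_{\{\bar\ell_j>2^{-h}\}}\leq\bar\ell_j\,\omega(2^h\bar\ell_j)\,.$$
Sum over the $j$ such that $J\leq j\wedge(n-j)<2J$. H\"older's inequality and Lemma \ref{L3} give
$$\sum_j\lambda_{j,h}*\bar\ell_{n-j}^{\,7/8}(x)\leq(2J\,2^{-h})^{1/8}\Big(\sum_j\ell_{n-j}*\bar\lambda_{j,h}(x)\Big)^{7/8}\leq C\,2^{-h/8}J^{-5/16}\,\bar\ell_n(x)^{7/8}\,.$$
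It remains to sum over $h\geq0$ and over the powers of two $J$ with $2J>K$. \QED

\noindent{\bf Proof of Theorem \ref{T1}:}\hskip10pt (i) We have $\lambda+\beta=-\log(1-s\mu)$, whence $\nu\star D=N$ and $(1-s\mu)\star\nu=\exp(-\beta)$. By \eqref{add}, the $n$-th terms of $\exp(\pm\beta)$ are carried by $(-\infty,b_n]$. Taking tails gives the equation on $[b_n,\infty)$. The last inequality holds because $\nu_n\geq\lambda_n$.

(ii) We first check that for some $C_1\geq1$,
\begin{equation}\label{powers}
\overline{(\lambda^{\star r})_n}(x)\leq C_1^r\,\bar\ell_n(x)^{7/8}\qquad(r,n\geq1,\ x\in\R)\,.
\end{equation}
If $\bar N_n(x)<\e^{-\kappa n}$, the left-hand side is at most
$$\bar N_n(x)\sum_{k_1+\cdots+k_r=n}\frac1{k_1\cdots k_r}\leq\bar N_n(x)\,\e^{\kappa n/16}\Big(\sum_{k\geq1}\frac{\e^{-\kappa k/16}}k\Big)^r,$$
and $\bar N_n(x)\e^{\kappa n/16}\leq n\e^{-\kappa n/16}\bar\ell_n(x)^{7/8}$. So \eqref{powers} holds at such points for all $r$. At the other points it follows by induction on $r$ from Lemma \ref{L4} with $K=1$, starting from $\bar\lambda_n\leq2\bar\ell_n^{\,7/8}$. Summing exponential series, we obtain the bound for $\nu\star\nu=\exp(2\lambda)$, and also
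\begin{equation}\label{powers2}
(\lambda^{\star r}\star\bar\nu)_n\leq C_1^r\,\e^{C_1}\,\bar\ell_n^{\,7/8}\qquad(r\geq0,\ n\geq1)\,.
\end{equation}

We turn to $D$. Let $z=\bar\ell_n(x)$. If $z\leq1$, then $x\geq b_n$ and $\bar D_n(x)=0$. Suppose $z>1$. Differentiating $D=\exp(\beta)$ with respect to $s$ gives
$$\bar D_n(x)=\sum_{i=1}^n\frac in\,D_{n-i}*\bar\beta_i(x)\,.$$
The term $i=n$ is at most $z$. Let $i<n$ and $j=n-i$. The measure $D_j\leq j\ell_j$ is carried by points $y$ with $N_j([y,\infty))\geq j+1$. At such points, \eqref{super} gives $\bar\ell_i(x-y)\leq nz/(ij)\leq2z/(i\wedge j)$. Moreover $\bar\beta_i\leq\bar\ell_i\ind_{\{\bar\ell_i>1\}}$. Hence the $i$-th term vanishes unless $i\wedge j\leq2z$, and it is at most
$$(i\wedge j)\,(2z)^{1/8}\ \ell_j*\left(\bar\ell_i\,\omega(\bar\ell_i)\right)(x)\,.$$
Applying Lemma \ref{L3} for the powers of two $J\leq2z$, we find $\bar D_n(x)\leq Cz^{13/8}\leq Cz^{7/4}$.

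(iii) Expand $\nu_j$ into terms $\lambda_{k_1}*\cdots*\lambda_{k_r}/r!$. When $j>K$, one of the $k_i$ exceeds $K/r$. By symmetry, the sum in the statement is at most
$$\sum_{r\geq1}\frac r{r!}\sum_{K/r<k<n-K}\lambda_k*(\lambda^{\star(r-1)}\star\bar\nu)_{n-k}(x)\,.$$
By \eqref{powers2} and Lemma \ref{L4}, the inner sum is at most $C\,C_1^r(K/r)^{-1/4}\bar\ell_n(x)^{7/8}$.

(iv) The case $j=0$ is clear. Let $j\geq1$ and $i=n-j$. The function $\bar\lambda_i^{\,7/4}$ is the tail of a measure bounded by $\frac74\,\ell_i([y,\infty))^{3/4}\ell_i(\d y)$. By (ii) and \eqref{super},
$$D_j*\bar\lambda_i^{\,7/4}(x)\leq C\int\left(\ell_i([y,\infty))\,\bar\ell_j(x-y)\right)^{3/4}\bar\ell_j(x-y)\,\ell_i(\d y)\leq C\left(\frac{\bar N_n(x)}{ij}\right)^{7/4}.$$
Finally $\bar N_n(x)/(ij)\leq2\bar\ell_n(x)/(i\wedge j)$. \QED

\section{Applications to limit theorems}

\subsection{Locating the rightmost particle}

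Consider a branching random walk started from one particle at $0$. Each particle has a finite number $Z\geq1$ of children, with displacements $X_1,\ldots,X_Z$, and $\mu$ is the intensity of this point process. The displacements may be dependent. We assume that for some $B\geq1$ and all measurable $f\geq0$,
\begin{equation}\label{sib}
E\Big((Z-1)\sum_{i=1}^Zf(X_i)\Big)\leq B\int f\,\d\mu\,.
\end{equation}
This holds if $Z$ is bounded. It also holds if $E(Z^2)<\infty$ and each $X_i$ has law $\mu/m$ given $Z$. Let $Z_n$ be the size of generation $n$, let $M_n$ be its rightmost position, and put $u_n(x)=P(M_n>x)$. The mean number of particles above $x$ in generation $n$ is $\bar N_n(x)=n\bar\ell_n(x)$.

\begin{theorem}\label{T2}
{\rm (i)} We have $u_n(x)\leq C\,\bar\ell_n(x)^{7/8}$ for all $n\geq1$ and $x\in\R$.

\noindent{\rm (ii)} For every $z>0$ there is $c(z)>0$ such that $u_n(x)\geq c(z)$ whenever $\bar\ell_n(x)\geq z$. Apart from $z$, it depends only on $\eta$, $T$, $B$ and an upper bound for $m$.

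\noindent{\rm (iii)} Along any sequence $(n,x_n)$ with $n\to\infty$,
$$u_n(x_n)\to0\iff\bar\ell_n(x_n)\to0\,,\qquad u_n(x_n)\to1\iff\bar\ell_n(x_n)\to\infty\,.$$
\end{theorem}

\proof (i) We have $u_0=\bar\nu_0$ and $u_n\leq\min(1,\mu*u_{n-1})$. By Theorem \ref{T1}(i) and induction, $u_n\leq\bar\nu_n$. We conclude with Theorem \ref{T1}(ii).

(ii) Subtract from each displacement an independent uniform variable on a small interval $[0,\delta]$. This lowers $M_n$, preserves \eqref{norm} and \eqref{sib}, and changes $\bar\ell_n(x)$ arbitrarily little for given $n$ and $x$. We may thus suppose that $\mu$ has no atoms. Decreasing $z$ and increasing $x$, we may then suppose that $\bar\ell_n(x)=z\leq1$. In particular $x\geq b_n$ and $\bar\lambda_n(x)=z$.

Set $\varphi(t)=t-Bt^2$ for $0\leq t\leq1/(2B)$, and $\varphi(t)=1/(4B)$ for larger $t$. This function is concave and nondecreasing. It satisfies $0\leq t-\varphi(t)\leq2Bt^2$ for all $t\geq0$, and $\varphi(t)\geq t/(4B)$ for $t\leq1$. For $p_i\in[0,1]$, we have $1-\prod(1-p_i)\geq\sum p_i-(Z-1)\sum p_i^2$. Take $p_i=u_{k-1}(y-X_i)\wedge\frac1{2B}$ and use \eqref{sib}. We get
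\begin{equation}\label{lower}
u_k\geq\mu*\varphi(u_{k-1})\,,\qquad\hbox{hence}\qquad N_j*u_{k-j}\leq(4B)^ju_k\,.
\end{equation}
With $j=k=n$, this proves the claim for bounded $n$. We now take $n$ large.

Fix $K\geq1$ and define
$$v_i=\bar\nu_i\quad(i\leq K)\,,\qquad v_i=\ind_{[b_i,\infty)}\,\varphi(\mu*v_{i-1})\quad(i>K)\,.$$
By Theorem \ref{T1}(i) and induction, $0\leq v_i\leq\bar\nu_i$. We also have $v_i\leq A\varphi(u_i)\leq Au_i$, where $A=(4B)^{K+1}$. For $i\leq K$ this follows from $\bar\nu_i\leq\bar N_i$ and \eqref{lower}. For $i>K$ it follows by induction, since $v_i\leq\varphi(Au_i)\leq A\varphi(u_i)$.

For $i\geq1$, put $q_i=\ind_{[b_i,\infty)}(\mu*v_{i-1}-v_i)$. Then $q_i=0$ for $i\leq K$, and in general
$$0\leq q_i\leq\mu*v_{i-1}\,,\qquad q_i\leq2B\,\ind_{[b_i,\infty)}\bar\nu_i^{\,2}\leq C\bar\lambda_i^{\,7/4}\,.$$

We now combine two exact identities. First, $\check\nu\star v=D\star(1-s\mu)\star v$. The $i$-th term of $(1-s\mu)\star v$ equals $-q_i$ on $[b_i,\infty)$, with the convention $q_0=0$. If $y\leq b_j$, then $x-y\geq b_{n-j}$ by \eqref{add}. Therefore
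$$\sum_{j=0}^n\check\nu_j*v_{n-j}(x)+\sum_{j=0}^{n-1}D_j*q_{n-j}(x)=0\,.$$
Second, differentiating $\check\nu=\exp(-\lambda)$ and multiplying by $\nu$ gives $\sum_jj\,\check\nu_j*\bar\nu_{n-j}=-n\bar\lambda_n$. Hence
\begin{equation}\label{key}
z=\sum_{j=0}^n\check\nu_j*\Big(v_{n-j}-\frac jn\,\bar\nu_{n-j}\Big)(x)+\sum_{j=0}^{n-1}D_j*q_{n-j}(x)\,.
\end{equation}

In the first sum, the function in brackets is bounded in absolute value by
$$v_{n-j}+\frac Kn\bar\nu_{n-j}\ \hbox{ if }j\leq K\,,\qquad\bar\nu_{n-j}\ \hbox{ if }K<j<n-K\,,\qquad\frac Kn\bar\nu_{n-j}\ \hbox{ if }j\geq n-K\,.$$
In the second sum, the terms with $j\geq n-K$ vanish. For $j\leq K$, we have
$$\nu_j*v_{n-j}\leq AN_j*u_{n-j}\,,\qquad D_j*q_{n-j}\leq AN_{j+1}*u_{n-j-1}\,,$$
and both are at most $A^2u_n$ by \eqref{lower}. The remaining terms are bounded by parts (ii), (iii) and (iv) of Theorem \ref{T1}. Altogether,
$$z\leq2(K+1)A^2\,u_n(x)+C\,K/n+C\,K^{-1/4}\,,$$
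where $C$ does not depend on $K$. Choosing $K$ large and then $n$ large proves (ii).

(iii) The first equivalence follows from (i) and (ii).

Suppose that $\bar\ell_n(x_n)\to\infty$. By Lemma \ref{L2}, $\bar\ell_{n-j}(x_n)\to\infty$ for each $j$. Let $Z_j^+$ be the number of particles in $(0,\infty)$ in generation $j$. By (ii) and the branching property, for large $n$,
\begin{equation}\label{up}
1-u_n(x_n)\leq E\big((1-c(1))^{Z_j^+}\big)\,.
\end{equation}
Choose $\delta>0$ with $\bar N_T(\delta)>1$. The descendants of a given particle which gain more than $\delta$ in each successive period of $T$ generations form a supercritical Galton--Watson process. Since $Z_{kT}\to\infty$, almost surely one of the particles of the generations $kT$ starts such a process that survives. Thus $Z_{kT}^+\to\infty$ almost surely, and \eqref{up} gives $u_n(x_n)\to1$.

Suppose instead that $\bar\ell_n(x_n)$ is bounded along a subsequence. By \eqref{double} and (i), there is $j$ such that $u_{n-j}(x_n)\leq1/2$ along it. Then
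\begin{equation}\label{down}
1-u_n(x_n)\geq E\big(2^{-Z_j},\,M_j<0\big)\,.
\end{equation}
The right-hand side is positive, because $P(M_1<0)\geq\eta$ by \eqref{norm}. \QED

Now let particles move as a L\'evy process $\xi$ and split in two at rate $\gamma>0$, and let $M_t$ be the rightmost position. Then $u(t,x)=P(M_t>x)$ is the mild solution of the Fisher--KPP equation
$$\partial_tu=\hat{\mathcal L}u+\gamma u(1-u)\,,\qquad u(0,\cdot)=\ind_{(-\infty,0)}\,,$$
where $\hat{\mathcal L}$ is the generator of the dual process $-\xi$.

\begin{corollary}\label{C1}
Suppose that $\xi$ is not a linear drift minus a compound Poisson subordinator with jump rate in $[0,\gamma]$. Then the conclusions of Theorem \ref{T2} hold for large real $t$, with $u(t,x)$ in place of $u_n(x)$ and $t^{-1}\e^{\gamma t}P(\xi_t>x)$ in place of $\bar\ell_n(x)$.
\end{corollary}

\proof Let $n=\lfloor t\rfloor$ and observe the system at the multiples of $\delta=t/n$. This is a branching random walk with intensity $\e^{\gamma\delta}P(\xi_\delta\in\cdot)$. It satisfies \eqref{sib} with $B$ bounded as $\delta\to1$. Add a drift so that \eqref{norm} holds for $\delta=1$. By weak convergence, \eqref{norm} then holds for all $\delta$ close to $1$, with the same $T$ and with $\eta/2$. Hence (i), (ii), \eqref{up} and \eqref{down} hold uniformly. The system is almost surely continuous at each fixed time. By Fatou's lemma, as $\delta\to1$, the upper limit of the bound \eqref{up} is at most its value at $\delta=1$, and the lower limit of the bound \eqref{down} is at least its value at $\delta=1$. This yields (iii). \QED

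\subsection{Tightness and an inverse first-passage problem}

To pass from the scale of $\bar\ell_n$ to the spatial scale, we need a ratio limit theorem in the tradition of Chung and Erd\H{o}s \cite{CE} and Stone \cite{St}. We consider two cases.

The first case is $c_*<\infty$, which means that $\mu$ has a positive exponential moment. Let $y_*\leq\infty$ be the supremum of the support. The function $\vartheta^{-1}\log\hat\mu(\vartheta)$ is lower semicontinuous. It tends to $\infty$ at $0$ and to $y_*$ at $\infty$. By our standing assumption it takes values smaller than $y_*$. So $c_*<y_*$, and the infimum $c_*$ is attained at some $\theta\in(0,\infty)$.

The second case is that of a long-tailed measure: $\bar\mu>0$ and $\bar\mu(x+1)\sim\bar\mu(x)$ as $x\to\infty$. Then $c_*=\infty$, and we set $\theta=0$. In both cases, we write
$$\chi(j,y)=\e^{\theta y}\,\hat\mu(\theta)^{-j}\,,$$
so that $\chi(j,y)N_j(\d y)$ is a probability measure.

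\begin{lemma}\label{L5}
Fix $j\geq0$ and $y\in\R$, and consider the ratio $\bar N_{n-j}(x_n-y)/\bar N_n(x_n)$.

\noindent{\rm (i)} Suppose that $c_*<\infty$ and $x_n/n\to c_*$. Let $d$ be the span of $\mu$, with $d=0$ if $\mu$ is not carried by an arithmetic progression. Then the limit points of the ratio lie between $\chi(j,y-2d)$ and $\chi(j,y+2d)$.

\noindent{\rm (ii)} Suppose that $\mu$ is long-tailed and that $\bar\ell_n(x_n)$ has a limit in $(0,\infty)$. Then the ratio converges to $\chi(j,y)=m^{-j}$.
\end{lemma}

\proof (i) The function $\Gamma$ is concave and finite on $(-\infty,y_*)$, hence continuous at $c_*$, where it vanishes. So $\bar N_n(x_n)=\e^{o(n)}$. Put $\mu_\theta=\chi(1,\cdot)\mu$. On $\{S_n>x_n\}$ we have $\mu^{\otimes n}\leq\e^{o(n)}\mu_\theta^{\otimes n}$. Therefore, for an interval $I$ and $\delta>0$, the words with $S_n>x_n$ in which the frequency of letters in $I$ differs from $\mu_\theta(I)$ by more than $\delta$ have exponentially small weight. By symmetry,
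\begin{equation}\label{first}
\int_I\frac{\bar N_{n-1}(x_n-y)}{\bar N_n(x_n)}\,\mu(\d y)\ \longrightarrow\ \int_I\chi(1,y)\,\mu(\d y)\,.
\end{equation}

Let $G$ be the set of $(j,y)\in\Z\times\R$ such that, for every $\delta>0$ and every sequence with $x_n/n\to c_*$,
$$\limsup\frac{\bar N_{n-j}(x_n-y+\delta)}{\bar N_n(x_n)}\leq\chi(j,y+\delta)\,,\qquad\liminf\frac{\bar N_{n-j}(x_n-y-\delta)}{\bar N_n(x_n)}\geq\chi(j,y-\delta)\,.$$
Applying these inequalities to shifted sequences shows that $G$ is a group. By \eqref{first} with $I=[y-\delta,y+\delta]$ and monotonicity, $G$ contains $(1,y)$ for every $y$ in the support of $\mu$. So for each $j$, the set $\{y':(j,y')\in G\}$ is dense if $d=0$, and contains a translate of $d\Z$ if $d>0$. Choosing such a $y'$ on either side of $y$, with $\delta=|y'-y|$, gives the claim.

(ii) Cram\'er's theorem shows that $x_n/n\to\infty$. Let $X_1,\ldots,X_{n-1}$ be independent with law $\mu/m$, and set
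$$Y=\max(x-X_1-\cdots-X_{n-1},X_1,\ldots,X_{n-1})\geq x/n\,.$$
Singling out the largest letter, we find
$$nm^{n-1}E\big(\mu((Y,\infty))\big)\leq\bar N_n(x)\leq nm^{n-1}E\big(\mu([Y,\infty))\big)\,.$$
Shifting $x$ by $y$ changes $Y$ by at most $|y|$. Since $\mu$ is long-tailed, $\bar N_n(x_n-y)\sim\bar N_n(x_n)$, and likewise with $\bar N_{n-1}$.

Fatou's lemma now gives $\liminf\bar N_n(x_n)/\bar N_{n-1}(x_n)\geq m$. For the converse, fix $\delta>0$. If $R$ is large, the words with more than $\delta n$ letters above $R$ have weight at most $(2m)^n(\bar\mu(R)/m)^{\delta n}\leq\e^{-n}$. By symmetry,
$$\bar N_n(x_n)\leq\e^{-n}+\delta\bar N_n(x_n)+m\bar N_{n-1}(x_n-R)\,.$$
Thus $\bar N_n(x_n)\sim m\bar N_{n-1}(x_n)$, and we iterate. \QED

The inverse first-passage problem asks for a barrier whose crossing time has a prescribed law; see Klump and Savov \cite{KS} for L\'evy processes. We consider the geometric law and a random walk $S$ with step distribution $\mu/m$, for instance a L\'evy process observed at integer times. At time $n$, kill the walk if $S_n<a_n$, and with a suitable probability if $S_n=a_n$. The levels $a_n$ are chosen recursively, as large as possible, so that the lifetime $\tau$ satisfies $P(\tau>n)=m^{-n}$.

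\begin{corollary}\label{C2}
Suppose that $\mu$ has a positive exponential moment. Then the sequence $M_n-b_n$ is tight as $n\to\infty$, and $a_n=b_n+O(1)$.
\end{corollary}

\proof Cram\'er's theorem gives $b_n/n\to c_*$. For large $n$, $\bar\ell_n(b_n)\leq2$ and $\bar\ell_n(b_n-1)\geq1$. By Lemma \ref{L5}(i), the limit points of $\bar\ell_{n-j}(b_n-y)$ are within constant factors of $\chi(j,y)$, with constants independent of $y$. Tightness then follows from Theorem \ref{T2}. Taking $j=1$ also shows that $b_n-b_{n-1}$ is bounded for large $n$.

The functions $u^*_n(x)=m^nP(S_n>x,\tau>n)$ satisfy $u_n^*=\min(1,\mu*u^*_{n-1})$, and $a_n=\sup\{x:u^*_n(x)=1\}$. Hence $u_n\leq u_n^*\leq\bar\nu_n$, for any branching random walk as above with intensity $\mu$. The upper bound and Theorem \ref{T1}(ii) give $a_n\leq b_n+O(1)$. For $R$ large and all large $n$, tightness gives $\bar\mu(-R)\,u_{n-1}(b_{n-1}-R)\geq1$. Then $u^*_n(b_{n-1}-2R)=1$, so $a_n\geq b_n-O(1)$. \QED

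\noindent{\bf Remark.} Suppose that $\mu_\theta$ has mean $c_*$, and that the centered walk with this step law, divided by $d_n$, converges to a stable law of index $\alpha\in(1,2]$. The local limit theorem gives $\bar N_n(c_*n-y)\asymp\e^{\theta y}/d_n$ for $y=O(\log n)$. Hence
$$b_n=c_*n-\theta^{-1}\log(nd_n)+O(1)\,.$$
This contains the coefficients $3/2$ and $1+1/\alpha$. Corollary \ref{C2} requires neither this assumption nor that the mean of $\mu_\theta$ be $c_*$.

\subsection{Convergence in distribution}

In this last part, the displacements are independent with law $\mu/m$ and independent of $Z$, and $E(Z^2)<\infty$.

\begin{theorem}\label{T3}
Suppose that $\mu$ is long-tailed, or that it has a positive exponential moment and is not carried by an arithmetic progression. Then there is a random variable $W$ with values in $(0,\infty)$ such that
$$\lim_{n\to\infty}\ \sup_{x\in\R}\left|P(M_n\leq x)-E\left(\exp\left(-W\,\frac{\bar N_n(x)}n\right)\right)\right|=0\,.$$
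When $\mu$ has a positive exponential moment, it follows that $P(M_n-b_n\leq y)\to E(\exp(-W\e^{-\theta y}))$ for every $y\in\R$.
\end{theorem}

\proof The last assertion follows from the first, since $\bar\ell_n(b_n+y)\to\e^{-\theta y}$ by Lemma \ref{L5}(i). We prove the first in four steps.

1. {\it An identity.} We have $u_n=f(m^{-1}\mu*u_{n-1})$, where $f(t)=1-E((1-t)^Z)$ is an increasing bijection of $[0,1]$ with $f(t)\geq t$. Hence
$$q_n:=\mu*u_{n-1}-u_n=Q(u_n)\,,\qquad\hbox{where }Q(t)=mf^{-1}(t)-t\,.$$
The function $Q$ is continuous and $0\leq Q(t)\leq Ct^2$. By Theorem \ref{T2}(i), $q_n\leq C\bar\lambda_n^{\,7/4}$. Set $q_0=0$.

Let $\pi_n\leq N_n$ be the law of $M_n$, and put $R=\check\nu\star\pi$. Then $|R_j|\leq(j+1)N_j$, and
$$\bar R=\check\nu\star u=\bar D-D\star q\,.$$
By Theorem \ref{T1}, the first expression gives $|\bar R_j|\leq C\bar\ell_j^{\,7/8}$ for $j\geq1$, and the second gives $|\bar R_j|\leq C\bar\ell_j^{\,7/4}$. Thus
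\begin{equation}\label{local}
|\bar R_j|\leq C\,\bar\ell_j\,\omega(\bar\ell_j)\qquad(j\geq1)\,.
\end{equation}
Apply $s\,\d/\d s$ to the equation $(1-s\mu)\star u=u_0-q$, multiply by $D$, and use $D\star u=N\star\bar R$. We obtain
\begin{equation}\label{ident}
\sum_{j=0}^{n-1}\frac{n-j}n\left(\check\nu_j*u_{n-j}+D_j*q_{n-j}\right)=\frac1n\sum_{j=0}^{n-1}N_{n-j}*\bar R_j\,.
\end{equation}

2. {\it Passing to the limit.} Consider a sequence $(n,x_n)$ with $n\to\infty$ and $\bar\ell_n(x_n)\to z\in(0,\infty)$. If $c_*<\infty$, then $x_n/n\to c_*$. In both cases, Lemma \ref{L5} gives, for every $p=(j,y)\in\Z_+\times\R$,
$$\bar\ell_{n-j}(x_n-y)\to\zeta(p):=z\chi(p)\,.$$
By Helly's theorem, we may extract a subsequence along which $u_{n-j}(x_n-y)$ converges at every point to some $F(j,y)$. By Theorem \ref{T2}, $0<F\leq C\zeta^{7/8}$.

We view a sequence of measures $\alpha$ as a measure on $\Z_+\times\R$, and write $\alpha[g](p)=\int g(p+p')\alpha(\d p')$. Lemma \ref{L4} and Fatou's lemma show that $\int\chi^{7/8}\d\lambda<\infty$. Hence
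\begin{equation}\label{finite}
\int\chi^{7/8}\,\d\nu=\exp\Big(\int\chi^{7/8}\,\d\lambda\Big)<\infty\,.
\end{equation}

Evaluate \eqref{ident} at $(n,x_n)$. On the left, each term with $j$ fixed converges by bounded convergence. By Theorem \ref{T1}, the terms with $j>K$ add up to $O(K^{-1/4}+K/n)$. On the right, the terms with $j>K$ add up to $O(K^{-1/2}+K/n)$, by \eqref{local} and Lemma \ref{L3}. The $j$-th term on the right equals
$$\bar\ell_n(x_n)\int\frac{\bar N_{n-j}(x_n-y)}{\bar N_n(x_n)}\,R_j(\d y)\,.$$
The integrand and its limit $\chi(j,\cdot)$ are both probability densities with respect to $N_j$. By Scheff\'e's lemma, this term tends to $z\int\chi(j,y)R_j(\d y)$.

The series $c_1=\sum_j\int\chi(j,y)R_j(\d y)$ therefore converges, and it depends neither on $z$ nor on the sequence. The same argument applies at every shifted point, so
$$\Theta:=\check\nu[F]=c_1\zeta-D[Q(F)]\,.$$
By \eqref{finite}, $|\Theta|\leq C\zeta^{7/8}$, and Fubini's theorem gives $F=\nu[\Theta]$. If $c_1$ were nonpositive, then $\Theta$ and $F$ would be nonpositive as well. So $c_1>0$. By Theorem \ref{T1}(iv) and Fatou's lemma, $D[Q(F)]\leq C\zeta^{7/4}$. Consequently
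\begin{equation}\label{theta}
\left|\Theta-c_1\zeta\ind_{\{\zeta\leq1\}}\right|\leq C\zeta\,\omega(\zeta)\,.
\end{equation}

3. {\it The leading edge.} Let $\tilde\lambda$ and $\tilde\nu$ be the images of $\chi\lambda$ and $\chi\nu$ under the map $\log\chi$. Then $\tilde\nu$ is the convolution exponential of $\tilde\lambda$. By \eqref{finite}, $V(h)=\tilde\nu((-\infty,h])$ is finite, and so is $\tilde\lambda((-\infty,0])$.

If $\chi(j,y)>1$, then $N_j([y,\infty))<1$ by Markov's inequality, and so $y>b_j$. Hence $\lambda_j=\ell_j$ on this region. It follows that $\tilde\lambda$ coincides on $(0,\infty)$ with $\sum_jj^{-1}P(H_j\in\cdot)$, where $H$ is the random walk whose step law is the image of $\chi(1,\cdot)\mu$ under $\log\chi(1,\cdot)$. By the Spitzer--Baxter identity, the convolution exponential of this restriction is the renewal measure $U_+$ of the strict ascending ladder heights of $H$.

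So $\tilde\nu$ is the convolution of $U_+$ with a nonzero finite measure, and its mass on unit intervals is bounded. Two facts follow as $h\to\infty$. First, $V(h+h')\sim V(h)$ for each fixed $h'$. Second, $\int\omega(\e^{t-h})\tilde\nu(\d t)=o(V(h))$: the integral is bounded, and it tends to $0$ if $\tilde\nu$ is finite. Integrating \eqref{theta} against $\nu$, we conclude that
\begin{equation}\label{edge}
F(p)=(c_1+o(1))\,\zeta(p)\,V(-\log\zeta(p))\qquad\hbox{uniformly as }\zeta(p)\to0\,.
\end{equation}

4. {\it Identification.} We conclude with the argument of Lalley and Sellke \cite{LS}. Let $Y_1,\ldots,Y_{Z_k}$ be the positions in generation $k$, and write $\chi_i=\chi(k,Y_i)$. The branching property passes to the limit and gives
$$1-F(0,0)=E\Big(\prod_i(1-F(k,Y_i))\Big)\,.$$
We have $\max_i\chi_i\to0$ in probability as $k\to\infty$. This is clear if $\theta=0$. If $\theta>0$, it follows from Theorem \ref{T2}(i), because $\bar\ell_k(c_*k-y)\leq\e^{\theta y}/k$. Define
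$$W_k=c_1\sum_i\chi_i\,V(-\log\chi_i)\,.$$
By \eqref{edge}, $1-F(0,0)=\lim_kE(\e^{-zW_k})$. The variables $W_k$ depend neither on $z$ nor on the sequence $(n,x_n)$. Fix a subsequential limit $W$ of $(W_k)$ in distribution, with values in $[0,\infty]$. We have shown that
\begin{equation}\label{conv}
\bar\ell_n(x_n)\to z\in(0,\infty)\quad\Longrightarrow\quad P(M_n\leq x_n)\to E(\e^{-zW})\,.
\end{equation}

Given $z>0$ and a large $x$, take the first $n$ with $\bar\ell_n(x)\geq z$. Then $n\to\infty$ as $x\to\infty$, and $\bar\ell_n(x)\leq Cz+o(1)$ by Lemma \ref{L2}. So arbitrarily small and arbitrarily large limits $z$ occur in \eqref{conv}. By Theorem \ref{T2}, this forces $0<W<\infty$ almost surely. The same theorem then extends \eqref{conv} to $z=0$ and $z=\infty$, and uniform convergence follows by extracting subsequences. \QED

\noindent{\bf Remark.} When $\theta=0$, the identity $\nu\star R=\pi$ gives $c_1V(\infty)=\sum_{j\geq0}m^{-j}$. Thus, for every long-tailed displacement law, $W$ is distributed as $\frac m{m-1}\lim_km^{-k}Z_k$. For regularly varying tails this agrees with Durrett's theorem \cite{Du}. We have not proved an analogue of Theorem \ref{T3} in continuous time, where our result is Corollary \ref{C1}.

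\end{document}
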